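\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\veps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}

\title[Non-uniqueness for H\"older continuous scalar conductivities]{Non-uniqueness for H\"older continuous scalar conductivities and the threshold for unique continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension $n\geq3$, uniqueness in the Calder\'on problem with local data fails for scalar conductivities that are H\"older continuous of all orders below $1/2$. It also fails for full boundary data at any fixed positive frequency, and for the simultaneous recovery of diffusion and absorption in a semilinear equation around a cavity. The examples rest on a sharp result: unique continuation holds for all scalar conductivities with modulus of continuity $\omega$ if and only if $\int_0^1\omega(r)^{-2}\,dr=\infty$.
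\end{abstract}

\maketitle

\section{Introduction}

This paper asks how regular a scalar diffusion coefficient must be if boundary measurements are to determine it. The question goes back to Calder\'on \cite{Cal80}. In the plane, positive upper and lower bounds suffice \cite{AP06}. For $n\geq3$ and measurements on the whole boundary, uniqueness holds for piecewise analytic \cite{KV85}, smooth \cite{SU87} and Lipschitz \cite{HT13,CR16} conductivities. A recent preprint of Liu \cite{Liu26} reaches the H\"older exponents $\alpha>0.8146\ldots$ for $n=3$.

Measurements on an arbitrary open piece of the boundary are harder to use. For semilinear equations whose linear part is the Laplacian, they determine the nonlinearity \cite{KU20,LLLS21} and a cavity \cite{LLLS21}. Harrach and Lin \cite{HL23} proved that they determine the diffusion coefficient, the nonlinear absorption and the cavity at once, provided that the coefficients are piecewise analytic. The preprint \cite{OAI26b} gives uniqueness from such data for smooth conductivities. In the other direction, the preprint \cite{OAI26a} constructs two bounded measurable conductivities on a ball in $\R^3$ with the same full data. We know of no earlier counterexample, even for local data, with continuous positive scalar conductivities.

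The proofs in \cite{HL23} and \cite{OAI26b} depend on unique continuation. For matrix coefficients in dimension $n\geq3$, this property can fail in every H\"older class below Lipschitz, by the work of Pli\'s \cite{Pli63}, Miller \cite{Mil74} and Mandache \cite{Man98}. Filonov \cite{Fil01} even found a compactly supported eigenfunction. Daud\'e, Kamran and Nicoleau \cite{DKN20} turned the failure of unique continuation into non-uniqueness for anisotropic H\"older metrics with local data; see \cite{DHKN24} for anisotropic counterexamples at nonzero frequency. Scalar coefficients behave differently: Liu \cite{Liu26} proved unique continuation for scalar conductivities of class $C^{1/2}$. We show that his exponent is optimal, and we find the exact condition on the modulus of continuity.

Two ideas in our counterexamples are borrowed. As in \cite{Pli63,Mil74,Man98}, the solution dies out by passing through higher and higher frequencies. As in \cite{DKN20}, it is then used as a conformal factor. The difficulty is that a scalar coefficient, unlike a matrix, cannot be read off algebraically from a prescribed solution. We therefore prescribe only an approximate solution, made of wave packets, and correct the solution and the conductivity together. The linearization of this underdetermined problem is uniformly surjective, which we prove by a blow-up argument and a Liouville theorem along gradient lines.

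The exponent has a simple origin. At frequency $K$, packets of diameter $1/(\veps K)$ cause a relative error $\veps$, and $K$ may grow by a factor $1+\veps$ from one packet to the next. Hence $K'=\veps^2K^2$. A conductivity with modulus $\omega$ can absorb the error $\veps=\omega(1/K)$. With this choice, $K$ becomes infinite within a finite distance exactly if $\int_0^1\omega^{-2}<\infty$.

We now describe the model, which is that of \cite{HL23}. Let $\Omega\subset\R^n$, $n\geq3$, be a bounded smooth domain. Let $D\Subset\Omega$ be a smooth, possibly empty, open set such that $\Omega_D:=\Omega\setminus\overline D$ is connected, and let $\Gamma\subseteq\p\Omega$ be open and nonempty. For a continuous $\sigma>0$ on $\overline{\Omega_D}$ and a Carath\'eodory function $a$, consider
\begin{equation}\label{eq:model}
\begin{cases}
-\nabla\cdot(\sigma\nabla u)+a(x,u)=0&\text{in }\Omega_D,\\
u=0&\text{on }\p\Omega_D\setminus\Gamma.
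\end{cases}
\end{equation}
Solutions are weak solutions $u\in H^1(\Omega_D)$ with $a(\cdot,u)\in L^2(\Omega_D)$. Their flux on $\Gamma$ is defined by
\begin{equation}\label{eq:flux}
\langle\sigma\p_\nu u|_\Gamma,\varphi\rangle=\int_{\Omega_D}\big(\sigma\nabla u\cdot\nabla\varphi+a(x,u)\varphi\big)\,dx
\end{equation}
for $\varphi\in C^\infty(\overline{\Omega_D})$ vanishing on $\p\Omega_D\setminus\Gamma$. The measurements are
\[
\mathcal C^\Gamma_{\sigma,a,D}:=\big\{(u|_\Gamma,\sigma\p_\nu u|_\Gamma):\ u\text{ solves \eqref{eq:model}}\big\}.
\]
For $a=0$ this is the graph of the local Dirichlet-to-Neumann (DN) operator. We study three questions for H\"older continuous scalar $\sigma$.
\begin{itemize}
\item[(1)] Does $\nabla\cdot(\sigma\nabla u)=0$ have the unique continuation property?
\item[(2)] Does $\mathcal C^\Gamma_{\sigma,a,D}$ determine $\sigma$ and $a$? Does it at least determine $\sigma$ when $a=0$?
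\item[(3)] Do the full boundary data of $\nabla\cdot(\sigma\nabla u)+k^2u=0$, at a known frequency $k>0$, determine $\sigma$?
\end{itemize}
All three answers are negative below the exponent $1/2$.

Section \ref{sec:results} contains the precise statements, and Section \ref{sec:proofs} their proofs.

\section{The main results}\label{sec:results}

Throughout, $n\geq3$. A \emph{modulus} is a continuous, concave, strictly increasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. In particular, $\omega(r)/r$ is nonincreasing. We write
\[
\norm{f}_{C^\omega}:=\sup|f|+\sup_{x\neq x'}\frac{|f(x)-f(x')|}{\omega(|x-x'|)}.
\]
Our counterexamples exist under the following condition.

\begin{assum}\label{assum}
The modulus $\omega$ satisfies $\displaystyle\int_0^1\frac{dr}{\omega(r)^2}<\infty$.
\end{assum}

This holds for $\omega(r)=r^\alpha$ with $0<\alpha<1/2$. It also holds if $\omega(r)=r^{1/2}\log(1/r)$ for small $r$, and then $C^\omega$ is contained in $C^\alpha$ for all $\alpha<1/2$ at once.

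\begin{thm}[The threshold for unique continuation]\label{thm:ucp}
Let $\omega$ be a modulus.
\begin{itemize}
\item[(a)] Let Assumption \ref{assum} hold. Let $U\subset\R^n$ be a bounded smooth domain, $Q\subset U$ a closed ball, $\sigma_0\in C^\infty(\R^n)$ positive, and $\eta>0$. Then there are a positive scalar function $\sigma$ and $w\in C^\infty(\R^n\setminus Q)$ such that
\[
\nabla\cdot(\sigma\nabla w)=0\ \text{ in }\R^n\setminus Q,\qquad \supp w=\overline U\setminus Q,\qquad \norm{\sigma-\sigma_0}_{C^\omega}<\eta .
\]
Moreover, $\sigma$ is smooth in $U$ and equals $\sigma_0$ outside $U$.
\item[(b)] Let Assumption \ref{assum} fail. Let $\sigma>0$ be locally of class $C^\omega$ in a domain $O$, and let $c\in L^\infty_{\rm loc}(O)$. If $u\in H^1_{\rm loc}(O)$ solves $\nabla\cdot(\sigma\nabla u)+cu=0$ and vanishes on a nonempty open set, then $u=0$.
\end{itemize}
\end{thm}

The ball $Q$ has to be removed in (a) because of the maximum principle.

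For the inverse problem, suppose that $D\neq\emptyset$ or $\overline\Gamma\neq\p\Omega$. Then there are bounded smooth domains $U\subset\R^n$ with
\begin{equation}\label{eq:U}
U\cap\Gamma=\emptyset,\qquad U\cap\Omega_D\neq\emptyset,\qquad U\not\subset\overline{\Omega_D}.
\end{equation}
One example is a small ball centered on $\p\Omega_D\setminus\overline\Gamma$. If $D\neq\emptyset$, another is $U=\Omega$, and $\Gamma=\p\Omega$ is allowed.

\begin{thm}[Non-uniqueness from local data]\label{thm:local}
Let Assumption \ref{assum} hold, let $U$ satisfy \eqref{eq:U}, let $\sigma_0\in C^\infty(\R^n)$ be positive, and let $\eta>0$. Then there are positive functions $\sigma\in C^\omega(\overline{\Omega_D})$ and $\rho\in C^\infty(\overline{\Omega_D})$ such that $\sigma$ and $\tilde\sigma:=\rho^2\sigma$ have the following properties.
\begin{itemize}
\item[(a)] Both are within distance $\eta$ of $\sigma_0$ in $C^\omega(\overline{\Omega_D})$, are smooth in $U\cap\Omega_D$, and equal $\sigma_0$ outside $U$. They differ on a dense open subset of $U\cap\Omega_D$.
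\item[(b)] They have the same local DN operator, that is, $\mathcal C^\Gamma_{\sigma,0,D}=\mathcal C^\Gamma_{\tilde\sigma,0,D}$.
\item[(c)] More generally, for every $a$,
\[
\mathcal C^\Gamma_{\sigma,a,D}=\mathcal C^\Gamma_{\tilde\sigma,\tilde a,D},\qquad\text{where }\tilde a(x,y):=\rho(x)\,a(x,\rho(x)y).
\]
\end{itemize}
\end{thm}

For instance, $a=y^3$ gives $\tilde a=\rho^4y^3$. Thus the theorem of \cite{HL23} becomes false, for both coefficients, if piecewise analyticity is replaced by H\"older continuity of order below $1/2$. At a positive frequency we need neither a cavity nor an inaccessible part of the boundary.

\begin{thm}[Non-uniqueness from full data at a fixed frequency]\label{thm:full}
Let Assumption \ref{assum} hold, let $k>0$, and let $B\subset\R^n$ be a ball.
\begin{itemize}
\item[(a)] There are two different positive functions $\sigma,\tilde\sigma\in C^\omega(\R^n)$, equal to $1$ outside $B$, such that
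\[
\nabla\cdot(\sigma\nabla u)+k^2u=0\qquad\text{and}\qquad\nabla\cdot(\tilde\sigma\nabla\tilde u)+k^2\tilde u=0
\]
have the same Cauchy data on the whole boundary of every bounded smooth domain containing $\overline B$. They also have the same far-field patterns for all incident directions.
\item[(b)] There is a positive $\sigma\in C^\omega(\R^n)$, equal to $1$ outside $B$, such that $-\nabla\cdot(\sigma\nabla w)=k^2w$ has a nonzero solution $w\in C_c^\infty(B)$.
\end{itemize}
\end{thm}

\begin{rmk} We add three comments on the scope of these results.
\begin{itemize}
\item[(a)] Theorem \ref{thm:full}(a) is impossible for smooth coefficients. By \cite{SU87} the data then determine $\sigma^{-1/2}\Delta\sigma^{1/2}-k^2/\sigma$, and unique continuation gives $\sigma$.
\item[(b)] By periodizing the coefficient in Theorem \ref{thm:full}(b), we obtain a periodic operator $-\nabla\cdot\sigma\nabla$ with an eigenvalue of infinite multiplicity. This is a scalar counterpart of Filonov's example \cite{Fil01}.
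\item[(c)] The threshold is exact for unique continuation, but we do not prove uniqueness in the inverse problems on its other side. The two configurations in Theorem \ref{thm:local} have the same cavity. The case of zero frequency with $\overline\Gamma=\p\Omega$ and $D=\emptyset$ is not decided here.
\end{itemize}
\end{rmk}

\section{Proofs of the main results}\label{sec:proofs}

We begin with the model solutions that our construction resembles at the scale of one wavelength. A \emph{profile} is a triple $(s,\kappa,g_0)$, where $0\leq\kappa<1$ and $s,g_0$ are positive smooth functions on $\R$ with
\begin{equation}\label{eq:profile}
(sg_0')'-sg_0+\kappa^2g_0=0.
\end{equation}
Put $\tau:=\sqrt{1-\kappa^2}$. The \emph{exponential profiles} are those with $s=1$ and $g_0(y)=e^{\pm\tau y}$.

We also fix one \emph{guided profile}. Let $s>0$ be smooth, even and nondecreasing on $[0,\infty)$, with $s(0)<1$ and $s=1$ on $[1,\infty)$. The operator $f\mapsto-(sf')'+sf$ in $L^2(\R)$ has essential spectrum $[1,\infty)$. A test function that equals $1$ on $[-1,1]$ and decays slowly has Rayleigh quotient below $1$. So there is a lowest eigenvalue $\kappa^2\in(s(0),1)$, with a positive even eigenfunction $g_0$, which is a multiple of $e^{-\tau|y|}$ for $|y|\geq1$. The function $sg_0'$ vanishes at $0$ and at $\infty$, and its derivative $(s-\kappa^2)g_0$ changes sign once on $(0,\infty)$, from negative to positive. Hence
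\begin{equation}\label{eq:guided}
g_0'<0\ \text{ on }(0,\infty),\qquad g_0''(0)<0.
\end{equation}

Write $y=(y',y_n)\in\R^n$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. A \emph{model solution} is a function
\[
w_\infty(y)=g_0(y_n)W_\infty(y'),\qquad W_\infty(y')=\sum_jc_j\cos(e_j\cdot y'+\vartheta_j)\not\equiv0,
\]
where the profile is exponential or guided, the sum is finite, and the $e_j\in\R^{n-1}$ are unit vectors. By \eqref{eq:profile}, it solves $\nabla\cdot(s\nabla w_\infty)+\kappa^2w_\infty=0$ with $s=s(y_n)$.

\begin{lem}\label{lem:liouville}
Let $w_\infty$ be a model solution. Suppose that $\zeta\in C^\infty(\R^n)$ satisfies
\[
\nabla\cdot(s\nabla\zeta)+\kappa^2\zeta=0,\qquad\nabla w_\infty\cdot\nabla\zeta=0,\qquad\int_{\R^n}\langle y\rangle^{-n-1}g_0(y_n)|\zeta|\,dy<\infty.
\]
Then $\zeta=0$.
\end{lem}

\begin{proof}
Since $g_0'/g_0$ is bounded, interior estimates on unit balls give
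\begin{equation}\label{eq:growth}
|\zeta(y)|+|\nabla\zeta(y)|\leq C\langle y\rangle^{n+1}/g_0(y_n).
\end{equation}
The points $y$ with $W_\infty(y')\neq0$ are dense. Fix one of them. After changing the sign of $W_\infty$ if necessary, $b:=W_\infty(y')>0$. Let $Y(r)$, $r\geq0$, solve
\[
\dot Y'=\nabla W_\infty(Y'),\qquad\dot Y_n=\frac{g_0'}{g_0}(Y_n)\,W_\infty(Y'),\qquad Y(0)=y.
\]
This vector field is $\nabla w_\infty/g_0$, and it is bounded. So $\zeta(Y(r))=\zeta(y)$ and $|Y(r)|\leq C(1+r)$. The first equation gives $W_\infty(Y'(r))\geq b$.

For an exponential profile, $\frac{d}{dr}\log g_0(Y_n)\geq\tau^2b$. Letting $r\to\infty$ in \eqref{eq:growth} gives $\zeta(y)=0$.

For the guided profile, \eqref{eq:guided} shows that $Y_n(r)\to0$ exponentially. The trajectory starting at $(y',0)$ is $(Y'(r),0)$. Therefore, by \eqref{eq:growth},
\[
|\zeta(y)-\zeta(y',0)|=|\zeta(Y(r))-\zeta(Y'(r),0)|\leq C(1+r)^{n+1}|Y_n(r)|\to0.
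\]
Thus $\zeta$ does not depend on $y_n$, and $s(y_n)\Delta_{y'}\zeta+\kappa^2\zeta=0$. As $s$ is not constant and $\kappa>0$, this forces $\zeta=0$.
\end{proof}

\subsection{An approximate solution}\label{sub:approx}

Assumption \ref{assum} is in force in Sections \ref{sub:approx}--\ref{sub:inverse}. Fix a positive $\sigma_0\in C^\infty(\R^n)$, and $t\in C^\infty(\R^n)$ such that $U=\{|t|<1\}$ is a bounded domain. We treat two cases together.
\begin{itemize}
\item[(A)] The profile is $s=1$, $\kappa=0$, $g_0(y)=e^{-y}$. The function $t$ is positive, and $G=U\setminus Q_0$ for a closed ball $Q_0\subset U$.
\item[(B)] The profile is the guided one, and $G=U$.
\end{itemize}
In both cases we assume that $\nabla t\neq0$ on $\overline G$. The construction depends on a parameter $\lambda$, which is always taken sufficiently large. Constants do not depend on $\lambda$ unless we say so.

\medskip\noindent\emph{The scales.} Let $I(r):=\int_0^r\omega^{-2}$ and $\delta:=I(1/\lambda)^{1/2}$, so that $\delta\to0$ as $\lambda\to\infty$. Define $N\geq\lambda$ and $\veps$ on $(-1,1)$ by
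\[
I\big(1/N(t)\big)=\delta^2(1-|t|),\qquad\veps:=\delta\,\omega(1/N).
\]
Then $N(0)=\lambda$, and $N\to\infty$ as $|t|\to1$. We have
\begin{equation}\label{eq:scales}
|(1/N)'|=\veps^2\ \ (t\neq0),\qquad 1/N\leq\veps^2,\qquad\lim_{\lambda\to\infty}\sup\veps=0.
\end{equation}
The second relation follows from $\delta^2\geq I(1/N)\geq N^{-1}\omega(1/N)^{-2}$. We regard functions of $t$ also as functions on $U$, and put
\[
K:=N|\nabla t|,\qquad\ell:=\frac1{\veps N}\leq\veps.
\]
Here $K$ is the local frequency, which is comparable to $N$ near $\overline G$, and $\ell$ is the size of the wave packets.

These functions vary slowly. Fix $L>0$. If $\lambda$ is large, $p\in G$ and $|x-p|\leq L\ell(p)$, then $x\in U$ and
\begin{equation}\label{eq:slow}
\frac{N(x)}{N(p)},\ \frac{\veps(x)}{\veps(p)},\ \frac{K(x)}{K(p)},\ \frac{\ell(x)}{\ell(p)}=1+O(\veps(p)),\qquad\nabla t(x)=\nabla t(p)+O(\veps(p)).
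\end{equation}
Indeed, follow the segment from $p$ to $x$. As long as $N/N(p)\in[\frac12,2]$, concavity gives $\veps\leq2\veps(p)$. So $1/N$ changes by at most $C\veps(p)^2\ell(p)=C\veps(p)/N(p)$, and $N/N(p)$ never leaves that interval. This proves the claim for $N$. The other claims follow from the concavity of $\omega$ and from $\ell\leq\veps$.

\medskip\noindent\emph{The amplitude.} Let $h:=-g_0'/(\tau g_0)$. In case (A), $h=1$. In case (B), $h(y)$ has the sign of $y$, and $|h(y)|=1$ for $|y|\geq1$. Define
\[
\theta(t):=h(\lambda t)\sqrt{N(t)^2-\kappa^2\lambda^2},\qquad g(t):=\frac1\lambda\exp\Big(-\int_0^t\theta\Big).
\]
The square root lies between $\tau N$ and $N$, and its derivative is $O(\veps^2N^2)$. In particular, $g'$ is locally Lipschitz and $|g'|\leq CNg$.

\medskip\noindent\emph{The wave packets.} Choose a maximal family of points $x_1,x_2,\ldots\in G$ for which the balls $B(x_j,\ell_j/4)$, $\ell_j:=\ell(x_j)$, are disjoint. By \eqref{eq:slow}, the balls $B(x_j,\ell_j)$ cover $G$, and the balls $B(x_j,3\ell_j)$ form a locally finite family in $U$. Call $i\neq j$ \emph{neighbors} if $B(x_i,3\ell_i)$ meets $B(x_j,3\ell_j)$. By \eqref{eq:slow} and a comparison of volumes, each index has at most $M=M(n)$ neighbors.

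We choose unit vectors $e_j\perp\nabla t(x_j)$ inductively so that
\begin{equation}\label{eq:separated}
|e_i\pm e_j|\geq c_n>0\qquad\text{for all neighbors }i,j.
\end{equation}
This is possible because $\nabla t(x_j)^\perp$ contains a unit circle, which cannot be covered by $2M$ balls of a sufficiently small radius $c_n$. It is the only place where we use $n\geq3$.

Fix $\chi\in C_c^\infty(B(0,2))$ with $0\leq\chi\leq1$ and $\chi=1$ on $B(0,1)$, and set
\[
W(x):=\sum_j\chi\Big(\frac{x-x_j}{\ell_j}\Big)\cos\big(K(x_j)\,e_j\cdot x\big),\qquad w_0:=gW.
\]
The function $w_0$ will be an approximate solution for the operator
\[
P:=\Delta+\nabla\log\sigma_*\cdot\nabla+q,\qquad\sigma_*:=\sigma_0\,s(\lambda t),\qquad q:=\frac{\kappa^2\lambda^2|\nabla t|^2}{s(\lambda t)}.
\]
Note that $0\leq q\leq CK^2$.

\begin{lem}\label{lem:approx}
Almost everywhere in $G$,
\[
|w_0|\leq Cg,\qquad|\nabla w_0|\leq CKg,\qquad|Pw_0|\leq C\veps K^2g,\qquad g\leq2/N.
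\]
For fixed $\lambda$ and every $j\geq0$, we have $K^jg\to0$ at $\p U$.
\end{lem}

\begin{proof}
At most $M+1$ terms of $W$ are nonzero at any point, and a derivative falling on a cutoff costs a factor $O(\veps K)$. Together with \eqref{eq:slow} and $e_j\perp\nabla t(x_j)$, this gives $|W|\leq C$, $|\nabla W|\leq CK$ and
\begin{equation}\label{eq:W}
\Delta W+K^2W=O(\veps K^2),\qquad\nabla t\cdot\nabla W=O(\veps K).
\end{equation}
This proves the first two bounds. With $s$ and $s'$ evaluated at $\lambda t$, we compute
\begin{align*}
\frac{Pw_0}{g}={}&|\nabla t|^2EW+(\Delta W+K^2W)+\Big(\lambda\frac{s'}s-2\theta\Big)\nabla t\cdot\nabla W\\
&-\theta W\Delta t+\nabla\log\sigma_0\cdot\frac{\nabla w_0}g,
\end{align*}
where
\[
E:=\theta^2-\theta'-\lambda\frac{s'}s\theta-N^2+\frac{\kappa^2\lambda^2}s.
\]
The terms in the second line are $O(K)$, hence $O(\veps^2K^2)$ by \eqref{eq:scales}. In view of \eqref{eq:W}, it suffices to show that $E=O(\veps^2N^2)$.

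In case (A), and in case (B) for $|t|\geq1/\lambda$, we have $E=-\theta'=O(\veps^2N^2)$. In case (B) for $|t|\leq1/\lambda$, \eqref{eq:scales} gives $N=\lambda(1+O(\veps^2))$. Therefore
\[
E=\lambda^2\Big(\tau^2h^2-\tau h'-\frac{s'}s\tau h-1+\frac{\kappa^2}s\Big)(\lambda t)+O(\veps^2\lambda^2),
\]
and the bracket vanishes by \eqref{eq:profile}.

Finally, we consider $t\geq0$ in case (A) and all $t$ in case (B). For $|t|\leq1/\lambda$ we have $g\leq1/\lambda\leq2/N$. For $|t|\geq1/\lambda$,
\[
\frac{d}{d|t|}\log(N^jg)\leq(j\veps^2-\tau)N.
\]
For $j=1$ the right-hand side is negative, so $Ng\leq2$. For every $j$ it is negative near $|t|=1$, since $\veps\to0$ there. Hence all $N^jg$ are bounded, and so they all tend to zero at $\p U$.
\end{proof}

Around $p\in G$ we use the variable $y=K(p)(x-p)$, and we write $B_R=\{|y|<R\}$. For fixed $R$ and large $\lambda$, \eqref{eq:slow} applies on $B_R$. The rescaled quantities are
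\[
g_p(y):=\frac{g(x)}{g(p)},\quad w_p(y):=\frac{w_0(x)}{g(p)},\quad b_p(y):=\frac{\nabla\log\sigma_*(x)}{K(p)},\quad q_p(y):=\frac{q(x)}{K(p)^2}.
\]

\begin{lem}\label{lem:limits}
Let $\lambda_m\to\infty$ and $p_m\in G$. Along a subsequence, and after a rigid motion of the variable $y$, there are a constant $c>0$ and a model solution $w_\infty$, with profile $(s_\infty,\kappa_\infty,g_\infty)$, such that
\begin{gather*}
g_{p_m}\to cg_\infty,\qquad w_{p_m}\to cw_\infty\qquad\text{in }C^1_{\rm loc}(\R^n),\\
b_{p_m}\to\nabla\log s_\infty,\qquad q_{p_m}\to\kappa_\infty^2/s_\infty\qquad\text{locally uniformly}.
\end{gather*}
\end{lem}

\begin{proof}
After passing to a subsequence and rotating, $\nabla t(p_m)/|\nabla t(p_m)|$ tends to the $n$-th coordinate vector. Then $t(x)=t(p_m)+(y_n+o(1))/N(p_m)$, locally uniformly in $y$. Also $\nabla_y\log g_{p_m}=-\theta\nabla t/K(p_m)$.

Suppose that we are in case (B) and that $\lambda_mt(p_m)$ has a finite limit $y_0$. Then $N(p_m)/\lambda_m\to1$. The limits of $g_{p_m}$, $b_{p_m}$ and $q_{p_m}$ are those of the guided profile, evaluated at $y_n+y_0$, and we translate $y_0$ away. Otherwise we may assume that $s(\lambda_mt)=1$ and $h(\lambda_mt)=\pm1$ on each $B_R$ for large $m$. We then obtain an exponential profile with $\kappa_\infty=\lim\kappa\lambda_m/N(p_m)\leq\kappa$.

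It remains to consider $W$. On a fixed ball $B_R$ and for large $m$, only the indices $j$ with $p_m\in B(x_j,3\ell_j)$ contribute. There are at most $M+1$ of them, and they are mutual neighbors. Along a subsequence their cutoffs converge to constants, and one of these constants is $1$. Their phases at $y=0$ converge modulo $2\pi$. Their wave vectors converge to unit vectors orthogonal to the $y_n$-axis, which are distinct up to sign by \eqref{eq:separated}. So $W$ converges in $C^1_{\rm loc}$ to a trigonometric sum $W_\infty(y')\not\equiv0$.
\end{proof}

\subsection{The linearized problem}

We will look for an exact solution $w_0+v$ and a conductivity $\sigma_*e^\beta$. The corresponding linear operator is
\[
\cA(\beta,v):=Pv+\nabla\beta\cdot\nabla w_0-q\beta w_0.
\]
If $\beta(x)=\hat\beta(y)$ and $v(x)=g(p)\hat v(y)$, then $\cA(\beta,v)=K(p)^2g(p)\,\cA_p(\hat\beta,\hat v)$, where
\[
\cA_p(\hat\beta,\hat v):=\Delta\hat v+b_p\cdot\nabla\hat v+q_p\hat v+\nabla\hat\beta\cdot\nabla w_p-q_p\hat\beta w_p.
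\]
We first prove a local estimate in the rescaled variable. For $\beta,v\in C_c^\infty(\R^n)$, put
\[
|(\beta,v)|_*:=\sup_\gamma\frac{\norm{\p^\gamma\beta}_\infty}{(|\gamma|!)^2}+\norm v_{C^1},
\]
where $\gamma$ runs over all multi-indices. The factorials only serve to make the final conductivity smooth in $G$.

\begin{lem}\label{lem:local}
For every $\eta>0$ there is $R\geq1$ with the following property. For all large $\lambda$, all $p\in G$ and all real $\psi\in L^1(B_R)$, there are $\beta,v\in C_c^\infty(B_R)$ with $|(\beta,v)|_*\leq R$ and
\begin{equation}\label{eq:local}
\int\psi\,\cA_p(\beta,v)\,dy\geq\int_{B_1}g_p|\psi|\,dy-\eta\int_{B_R}\langle y\rangle^{-n-1}g_p|\psi|\,dy.
\end{equation}
\end{lem}

\begin{proof}
Otherwise the property fails for every $R=m\in\mathbb N$, with some $p_m$, some $\psi_m$, and a parameter $\lambda_m$ that we can take as large as we wish. The choice $(\beta,v)=0$ shows that the right-hand side of \eqref{eq:local} is positive. So we can normalize $\psi_m$ to get
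\begin{equation}\label{eq:normalized}
\int_{B_1}g_{p_m}|\psi_m|=1,\qquad\int_{B_m}\langle y\rangle^{-n-1}g_{p_m}|\psi_m|\leq\frac1\eta.
\end{equation}
By homogeneity,
\begin{equation}\label{eq:almost}
\Big|\int\psi_m\,\cA_{p_m}(\beta,v)\Big|\leq\frac1m|(\beta,v)|_*\qquad\text{for all }\beta,v\in C_c^\infty(B_m).
\end{equation}
Pass to the subsequence of Lemma \ref{lem:limits}. Then $(\psi_m)$ is bounded in $L^1_{\rm loc}$.

We claim that it is precompact in $L^1_{\rm loc}$. Fix $L\geq1$ and $\varphi\in C_c^\infty(B_L)$. The coefficients of $\cA_{p_m}$ are locally bounded, so \eqref{eq:almost} with $(\beta,v)=(0,\varphi V)$ gives
\[
\Big|\int\varphi\psi_m\,\Delta V\Big|\leq C\norm V_{C^1(B_L)}\qquad\text{for all }V\in C^\infty(\R^n).
\]
Let $f\in C_c^\infty(B_{2L})$ with $|f|\leq1$. Its Newtonian potential $V_f$ is bounded in $C^{1,1/2}(B_{2L})$, uniformly in $f$. We take $V=V_f(\cdot+z)-V_f$ with $|z|<1$, and then the supremum over $f$. This gives
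\[
\norm{(\varphi\psi_m)(\cdot-z)-\varphi\psi_m}_{L^1}\leq C|z|^{1/2}.
\]
The Kolmogorov--Riesz theorem proves the claim.

Let $\psi$ be a limit point. By \eqref{eq:normalized}, $\psi\neq0$ and $\langle y\rangle^{-n-1}g_\infty\psi$ is integrable. By Lemma \ref{lem:limits} and the equation for $w_\infty$, the functions $\cA_{p_m}(\beta,v)$ converge uniformly to
\[
s_\infty^{-1}\big(\nabla\cdot(s_\infty\nabla v)+\kappa_\infty^2v+c\,\nabla\cdot(s_\infty\beta\nabla w_\infty)\big).
\]
Put $\zeta:=\psi/s_\infty$. Taking $\beta=0$ in \eqref{eq:almost}, we get $\nabla\cdot(s_\infty\nabla\zeta)+\kappa_\infty^2\zeta=0$. In particular $\zeta$ is smooth. Taking $v=0$, we get $\int s_\infty\beta\,\nabla w_\infty\cdot\nabla\zeta=0$ whenever $|(\beta,0)|_*<\infty$. This includes all bump functions of Gevrey order $3/2$, which can be chosen nonnegative and supported in any given ball. Hence $\nabla w_\infty\cdot\nabla\zeta=0$. Lemma \ref{lem:liouville} gives $\zeta=0$, a contradiction.
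\end{proof}

Let $X$ be the Banach space of real pairs $z=(\beta,v)$, with $\beta$ smooth and $v$ locally Lipschitz in $G$, for which
\[
\norm z_X:=\max\Big\{\sup_\gamma\Big\|\frac{\p^\gamma\beta}{(|\gamma|!)^3\veps K^{|\gamma|}}\Big\|_\infty,\ \Big\|\frac v{\veps g}\Big\|_\infty,\ \Big\|\frac{\nabla v}{\veps Kg}\Big\|_\infty\Big\}
\]
is finite. Let $Y$ be the space of real measurable $f$ with $\norm f_Y:=\norm{f/(\veps K^2g)}_\infty<\infty$. All these suprema are taken over $G$.

\begin{lem}\label{lem:solve}
There is $C_0$ such that, for all large $\lambda$ and all $f\in Y$, the equation $\cA z=f$ in $\mathcal D'(G)$ has a solution with $\norm z_X\leq C_0\norm f_Y$.
\end{lem}

\begin{proof}
We first show that for every real $\psi\in C_c^\infty(G)$ there is $z$ with
\begin{equation}\label{eq:dual}
\norm z_X\leq C_0,\qquad\int_G\psi\,\cA z\,dx\geq\int_G\veps K^2g|\psi|\,dx.
\end{equation}
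Take $R$ from Lemma \ref{lem:local}, for a value $\eta=\eta(n)$ chosen below. Let $\mathcal P\subset\supp\psi$ be a maximal set of points for which the balls $B(p,1/(4K(p)))$ are disjoint. It is finite, and by \eqref{eq:slow} the balls $B(p,1/K(p))$ cover $\supp\psi$. Write $y_p=K(p)(x-p)$. For large $\lambda$, the values of $K$, $\veps$ and $\veps K^2$ on $\{|y_p|<R\}$ are within a factor $2$ of their values at $p$. The disjointness of the small balls therefore gives
\[
\sum_{p:\,|y_p|<R}\langle y_p\rangle^{-n-1}\leq C_n\qquad\text{for all }x,
\]
where $C_n$ depends only on $n$.

At each $p\in\mathcal P$ we apply Lemma \ref{lem:local} to $\psi$ and return to the variable $x$. This yields a pair $z_p$, supported in $\{|y_p|<R\}$, with
\[
\int\psi\,\cA z_p\,dx\geq K(p)^2\Big(\int_{|y_p|<1}g|\psi|\,dx-\eta\int_{|y_p|<R}\langle y_p\rangle^{-n-1}g|\psi|\,dx\Big).
\]
The sum $z:=4\sum_p\veps(p)z_p$ satisfies
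\[
\int\psi\,\cA z\,dx\geq4\Big(\frac12-2\eta C_n\Big)\int\veps K^2g|\psi|\,dx,
\]
and we choose $\eta=1/(8C_n)$. At a given $x$, at most $CR^n$ terms of the sum are nonzero. For these terms $g(p)\leq e^{CR}g(x)$, because $|\nabla\log g|\leq CK$. Also $K(p)^{|\gamma|}\leq2\,|\gamma|!\,K(x)^{|\gamma|}$. Hence $\norm z_X\leq C_0$, with $C_0$ independent of $\psi$ and $\lambda$. This proves \eqref{eq:dual}.

By the Arzel\`a--Ascoli theorem, the ball $\mathcal K=\{\norm z_X\leq C_0\}$ is compact with respect to locally uniform convergence of $v$ and of all derivatives of $\beta$. So $\cA\mathcal K$ is a convex, weak-$*$ compact subset of $\mathcal D'(G)$. If $\norm f_Y\leq1$, then \eqref{eq:dual} says that no test function separates $f$ from $\cA\mathcal K$. The Hahn--Banach theorem gives $f\in\cA\mathcal K$.
\end{proof}

\subsection{Exact solutions and the failure of unique continuation}

\begin{prop}\label{prop:exact}
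Let $F$ be real and smooth near $0$, with $F(0)=0$ and $F'(0)=1$. For all large $\lambda$ there are $\beta,w\in C^\infty(G)$ with
\begin{equation}\label{eq:exact}
\nabla\cdot(\sigma_*e^\beta\nabla w)+\kappa^2\lambda^2\sigma_0|\nabla t|^2F(w)=0\qquad\text{in }G
\end{equation}
and
\begin{equation}\label{eq:bounds}
|\beta|\leq C\veps,\qquad|\nabla\beta|\leq C\veps N,\qquad|w|\leq C/\lambda.
\end{equation}
The function $w$ vanishes on no nonempty open subset of $G$. Moreover, $w$ and all its derivatives tend to zero at $\p U$.
\end{prop}

\begin{proof}
Put $w=w_0+v$ and $z=(\beta,v)$. After division by $\sigma_*e^\beta$, equation \eqref{eq:exact} becomes $\cA z+\cR(z)=0$, where
\[
\cR(z):=Pw_0+\nabla\beta\cdot\nabla v+q\big(e^{-\beta}F(w_0+v)-w_0-v+\beta w_0\big).
\]
Lemma \ref{lem:approx} and \eqref{eq:scales} give $g\leq2\veps^2$ and $\norm{\cR(0)}_Y\leq C_1$. Consider the ball $\norm z_X\leq2C_0C_1$. On it, the derivative of the last bracket with respect to $v$ is $e^{-\beta}F'(w)-1=O(\veps)$. Its derivative with respect to $\beta$ is $w_0-e^{-\beta}F(w)=O(\veps g)$. Also $\nabla\beta=O(\veps K)$ and $\nabla v=O(\veps Kg)$. So $\cR$ is a Lipschitz map from this ball to $Y$, with constant at most $C\sup\veps$. For large $\lambda$ this is at most $1/(2C_0)$.

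We use the iteration of Graves \cite{Gra50}. Let $z_0=0$, and use Lemma \ref{lem:solve} to solve successively
\[
\cA z_1=-\cR(0),\qquad\cA(z_{j+1}-z_j)=\cR(z_{j-1})-\cR(z_j)\quad(j\geq1).
\]
By induction, $\norm{z_{j+1}-z_j}_X\leq2^{-j}C_0C_1$ and $\cA z_{j+1}=-\cR(z_j)$. The limit $z$ solves $\cA z+\cR(z)=0$, and $\norm z_X\leq2C_0C_1$. This gives \eqref{eq:exact} and \eqref{eq:bounds}. Since $\beta$ is smooth, so is $w$.

Fix $p\in G$. As $|v|\leq C\veps g$, the rescaled function $w/g(p)$ has the same limit points as $w_p$ when $\lambda\to\infty$. These are nonzero by Lemma \ref{lem:limits}, so $w\not\equiv0$ for large $\lambda$. The set $G$ is connected, the coefficients in \eqref{eq:exact} are smooth in $G$, and $|F(w)|\leq C|w|$. By classical unique continuation, $w$ vanishes on no nonempty open subset of $G$.

Finally, fix $\lambda$ and let $p$ approach $\p U$. On $B_1$, the rescaled function $w/g(p)$ is uniformly Lipschitz. It solves a semilinear equation with principal part $\Delta$ whose coefficients are bounded, together with all their derivatives, uniformly in $p$. Interior estimates give $|\p^\gamma w(p)|\leq C_\gamma K(p)^{|\gamma|}g(p)$, which tends to zero by Lemma \ref{lem:approx}.
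\end{proof}

We extend $\beta$ and $w$ by zero outside $U$. Then $w$ is smooth across $\p U$. The flux $\sigma_*e^\beta\nabla w$ is continuous and vanishes on the smooth hypersurface $\p U$, so \eqref{eq:exact} holds weakly across $\p U$. In case (A) we multiply $\beta$ by a fixed smooth cutoff that vanishes near $Q_0$. This preserves \eqref{eq:bounds}, and \eqref{eq:exact} still holds in the interior of the set where the cutoff equals $1$. In both cases $\beta$ is now continuous on $\R^n$, and we claim that
\begin{equation}\label{eq:modulus}
\norm\beta_{C^\omega(\R^n)}\leq C\delta.
\end{equation}

To see this, let $r=|x-x'|>0$, and set $N=\infty$ outside $U$. On the closed set $\{N\geq1/r\}$ we have $|\beta|\leq C\delta\omega(r)$. On its complement, concavity gives
\[
|\nabla\beta|\leq C\delta N\omega(1/N)\leq C\delta\,\omega(r)/r.
\]
We split the segment from $x$ to $x'$ at its first and last points in the closed set, if there are any. The two bounds then give $|\beta(x)-\beta(x')|\leq C\delta\omega(r)$, which proves \eqref{eq:modulus}.

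\begin{proof}[Proof of Theorem \ref{thm:ucp}(a)]
Let $Q_0$ be a closed ball in the interior of $Q$. Take a Morse function $d\in C^\infty(\overline U)$ with $d>0$ in $U$, and with $d=0$ and $\nabla d\neq0$ on $\p U$. By a compactly supported diffeomorphism of $U$, move its finitely many critical points into the interior of $Q_0$; this is the construction of \cite[Lemma 1.1]{FI96}. Put $t=1-d/(2\max d)$, and extend $t$ smoothly so that $t>1$ outside $\overline U$.

We are in case (A). Apply Proposition \ref{prop:exact} with $F(w)=w$, and choose the cutoff above equal to $1$ outside $Q$. Since $\kappa=0$, the functions $\sigma=\sigma_0e^\beta$ and $w$ solve $\nabla\cdot(\sigma\nabla w)=0$ in $\R^n\setminus Q$, and $\supp w=\overline U\setminus Q$ there. By \eqref{eq:modulus}, $\norm{\sigma-\sigma_0}_{C^\omega}\leq C\delta$, which is less than $\eta$ for large $\lambda$.
\end{proof}

\subsection{Non-uniqueness in the inverse problems}\label{sub:inverse}

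Let $\rho>0$ be smooth, and write $\tilde\sigma=\rho^2\sigma$, $\tilde u=u/\rho$ and $\tilde\varphi=\varphi/\rho$. Both proofs use the pointwise identity behind the Liouville transformation,
\begin{equation}\label{eq:gauge}
\tilde\sigma\nabla\tilde u\cdot\nabla\tilde\varphi=\sigma\nabla u\cdot\nabla\varphi-\sigma\nabla\rho\cdot\nabla(u\varphi/\rho).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By \eqref{eq:U} there is a closed ball $Q\subset U\setminus\overline{\Omega_D}$. Take $\sigma$ and $w$ from Theorem \ref{thm:ucp}(a), with $\eta/2$ in place of $\eta$. Put $\rho=1+\mu w$ with $\mu\neq0$ small. Then (a) holds. Since $\Gamma\cap U=\emptyset$, we have $\rho=1$ and $\nabla\rho=0$ on $\Gamma$.

Let $u\in H^1(\Omega_D)$, and let $\varphi\in C^\infty(\overline{\Omega_D})$ vanish on $\p\Omega_D\setminus\Gamma$. The field $\sigma\nabla\rho$ is continuous and divergence free near $\overline{\Omega_D}$. Hence
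\[
\int_{\Omega_D}\sigma\nabla\rho\cdot\nabla(u\varphi/\rho)\,dx=\int_{\p\Omega_D}\sigma\p_\nu\rho\,\frac{u\varphi}\rho\,dS=0,
\]
because $\p_\nu\rho=0$ on $\Gamma$ and $\varphi=0$ on the rest of the boundary. Also $\tilde a(x,\tilde u)\tilde\varphi=a(x,u)\varphi$. By \eqref{eq:gauge}, the integral in \eqref{eq:flux} does not change when $(\sigma,a,u,\varphi)$ is replaced by $(\tilde\sigma,\tilde a,\tilde u,\tilde\varphi)$.

Taking $\varphi$ compactly supported, we see that $u\mapsto\tilde u$ is a bijection between the solutions of the two problems \eqref{eq:model}. It preserves the traces and the fluxes on $\Gamma$, since $\rho=1$ there. This proves (c), and (b) is the case $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:full}]
After a translation, $B=B(0,4b)$. Choose a smooth $t$ with $t=|x|/b-2$ for $|x|\geq b/2$ and $t<-1$ for $|x|<b/2$. Then $U=\{b<|x|<3b\}$. In case (B) with $\sigma_0=1$, Proposition \ref{prop:exact} and \eqref{eq:modulus} give a positive $\hat\sigma\in C^\omega(\R^n)$, equal to $1$ outside $U$, and a nonzero $w\in C_c^\infty(B)$ with
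\[
\nabla\cdot(\hat\sigma\nabla w)+(\kappa\lambda/b)^2F(w)=0,\qquad\supp w=\overline U,\qquad|w|<1/2.
\]
Given $\Lambda>0$, multiply $\hat\sigma$ by a positive smooth function that equals $\Lambda(b/\kappa\lambda)^2$ near $\overline U$ and equals $1$ outside $B$. The product $\sigma$ satisfies
\[
\nabla\cdot(\sigma\nabla w)+\Lambda F(w)=0\qquad\text{in }\R^n.
\]
Part (b) is the case $F(w)=w$, $\Lambda=k^2$.

For (a), take $F(w)=\frac12\big(1+w-(1+w)^{-1}\big)$ and $\Lambda=2k^2$. Then $\rho:=1+w$ is positive, $\rho\not\equiv1$, and
\[
\nabla\cdot(\sigma\nabla\rho)+k^2(\rho-\rho^{-1})=0.
\]
We test this equation with $u\varphi/\rho$ and use \eqref{eq:gauge}. For every bounded smooth domain $\Omega\supset\overline B$ and all $u\in H^1(\Omega)$, $\varphi\in C^\infty(\overline\Omega)$, we obtain
\[
\int_\Omega\big(\tilde\sigma\nabla\tilde u\cdot\nabla\tilde\varphi-k^2\tilde u\tilde\varphi\big)\,dx=\int_\Omega\big(\sigma\nabla u\cdot\nabla\varphi-k^2u\varphi\big)\,dx.
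\]
So $u\mapsto u/\rho$ is a bijection between the solutions of the two equations, and it does not change them outside $B$. It therefore preserves the Cauchy data, the incident wave, the radiation condition and the far-field pattern.
\end{proof}

\subsection{Unique continuation when the integral diverges}

The division by a mollified conductivity and the first-order factorization below follow the proof for $\omega(r)=r^{1/2}$ in \cite[Section 2]{Liu26}. To reach a general modulus, we let the slope of the Carleman weight obey the same law as the frequency in \eqref{eq:scales}.

\begin{proof}[Proof of Theorem \ref{thm:ucp}(b)]
Suppose that $u\neq0$. Then there is a ball $B\Subset O$ with $u=0$ in $B$, such that $\p B$ contains a point $p\in\supp u$. The inversion in $\p B$ is conformal, so near $p$ it transforms our equation into one of the same type. We may therefore assume instead that $\supp u\subset\overline B$ near $p$, that $p=0$, and that $B\subset\{x_n<0\}$.

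For small $T>0$, the cap $\overline B\cap\{x_n\geq-T\}$ lies in this neighborhood of $p$. We extend $u$ by zero from the cap to the half-space $\{x_n>-T\}$. We also extend $\sigma$ from a neighborhood of the cap to a function in $C^\omega(\R^n)$ with a positive lower bound.

Let $A\geq1$, and define a function $K$ of $x_n\geq-T$ by
\[
K'=\veps^2K^2,\qquad\veps:=A\,\omega(1/K),\qquad K(-T)=\lambda.
\]
It does not blow up, because $\int_0^1\omega^{-2}=\infty$. We take $\lambda\geq1$ so large that $\veps\leq1/2$. Let $\phi'=K$. The constants below depend on neither $A$ nor $\lambda$.

Let $\sigma^\flat(x)$ be the mollification of $\sigma$ at $x$ on the scale $1/K(x_n)$. Since $|(1/K)'|\leq1$,
\[
|\sigma-\sigma^\flat|\leq C\omega(1/K),\qquad|\nabla\sigma^\flat|\leq CK\omega(1/K).
\]
Let $\chi(x_n)$ be smooth, zero near $x_n=-T$, and equal to $1$ for $x_n\geq-T/2$. Put
\[
v:=\chi u,\qquad J:=\chi\frac\sigma{\sigma^\flat}\nabla u,\qquad H:=J-\nabla v,\qquad f:=\nabla\cdot J.
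\]
All of these have compact support in $\{x_n>-T\}$. The equation for $u$ gives
\begin{equation}\label{eq:errors}
|H|+\frac{|f|}K\leq C\omega(1/K)|\nabla v|+C\frac{|v|}K+C\,\mathbf 1_{\{x_n<-T/2\}}\big(|u|+|\nabla u|\big).
\end{equation}

Take the Fourier transform in $x'=(x_1,\ldots,x_{n-1})$, with dual variable $\xi$. The functions $y_\pm:=\hat J_n\pm|\xi|\hat v$ satisfy
\[
\p_ny_\pm=\pm|\xi|y_\pm+\hat f-i\xi\cdot(\hat H_1,\ldots,\hat H_{n-1})\mp|\xi|\hat H_n.
\]
Hence $Z_\pm:=e^\phi y_\pm/(K+|\xi|)$ satisfies
\[
\big|\p_nZ_\pm-(K\pm|\xi|)Z_\pm\big|\leq\veps^2K|Z_\pm|+2e^\phi\big(|\hat H|+|\hat f|/K\big).
\]
On the other hand, an integration by parts in $x_n$ gives, in $L^2(dx_n)$,
\[
\big\|\p_nZ_\pm-(K\pm|\xi|)Z_\pm\big\|^2=\norm{\p_nZ_\pm}^2+\big\|(K\pm|\xi|)Z_\pm\big\|^2+\norm{\veps KZ_\pm}^2.
\]
The term $\veps^2K|Z_\pm|$ is absorbed since $\veps\leq1/2$. Moreover, $\veps(K+|\xi|)\leq\big|K\pm|\xi|\big|+2\veps K$. We obtain a bound for $\norm{\veps e^\phi y_\pm}$. Integrating its square in $\xi$, we arrive at
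\[
\norm{\veps e^\phi\nabla v}_{L^2}\leq C\big\|e^\phi(|H|+|f|/K)\big\|_{L^2}.
\]

The weight $m:=e^\phi/K$ satisfies $(\log m)'=(1-\veps^2)K\geq K/2$, so it is increasing. As $v=0$ for $x_n>0$, and as $1/K\leq\omega(1/K)/\omega(1)$, it follows that
\[
\norm{mv}_{L^2}\leq T\norm{m\nabla v}_{L^2}\leq C\norm{\omega(1/K)e^\phi\nabla v}_{L^2}.
\]
We insert \eqref{eq:errors} into the previous estimate and fix $A$ large. The first two terms of \eqref{eq:errors} are then absorbed, and we get $\norm{mv}_{L^2}\leq Ce^{\phi(-T/2)}$.

Let $K_1:=K(-T/2)\geq\lambda$. For $x_n\geq-T/4$ we have $m\geq K_1^{-1}e^{\phi(-T/2)}e^{K_1T/8}$. Thus
\[
\norm u_{L^2(\{x_n>-T/4\})}\leq CK_1e^{-K_1T/8}\to0\qquad\text{as }\lambda\to\infty.
\]
This contradicts $0\in\supp u$.
\end{proof}

\end{document}
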